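\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\mP}{\mathfrak{P}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\ud}{\overline{d}}
\newcommand{\ld}{\underline{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle_x}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
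\newtheorem{cor}[lem]{Corollary}
\newtheorem{conj}[lem]{Conjecture}

\begin{document}

\title[Shifted primes and Fermat's Last Theorem]{Shifted primes, derangements and
Fermat's Last Theorem over number fields of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Freitas, Kraus and Siksek proved the asymptotic Fermat's Last Theorem over
totally real fields in which $2$ is totally ramified, under a condition on the
narrow class group. We remove both hypotheses, at the price of treating a positive
proportion of the prime exponents. In each degree, Fermat's Last Theorem holds for
a set of primes of positive upper logarithmic density over every totally real
field that contains none of finitely many fields different from $\Q$. This covers
all but finitely many primitive totally real fields of that degree.
Using a recent preprint of Hughes, we obtain lower density greater than $0.09$ for
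\emph{every} totally real $S_n$-field with $n\ge5$. Our general theorems extend to
fields with complex embeddings under Serre's modularity conjecture alone.
\end{abstract}
\maketitle

\section{Introduction}

For a number field $K\subset\overline{\Q}$ and a prime $p$, consider the equation
\begin{equation}\label{eqn:Fermat}
a^p+b^p+c^p=0,\qquad a,b,c\in\OO_K,\qquad abc\ne0.
\end{equation}
Write $\cP(K)$ for the set of primes $p$ for which it has no solution.
The \emph{asymptotic Fermat's Last Theorem} (asymptotic FLT) over $K$ says that
$\cP(K)$ contains all large primes. It is expected whenever $\zeta_3\notin K$.

Freitas, Kraus and Siksek \cite[Theorem 2]{FKS} prove asymptotic FLT for totally
real $K$ under two hypotheses:
\begin{enumerate}
\item[(a)] $2\OO_K=\mP^{[K:\Q]}$ for a prime $\mP$;
\item[(b)] the order of $\mP$ in the narrow class group is divisible by the $2$-part
of the narrow class number.
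\end{enumerate}
When $K$ has a complex embedding they assume in addition a form of Serre's
modularity conjecture and an Eichler--Shimura conjecture. Their proof verifies the
$S$-unit criteria of \cite{FS} and \cite{SS}. Later work treats the layers of
certain $\Z_\ell$-extensions \cite{FKS2} and fields in which $2$ and one other small prime
decompose in prescribed ways \cite{FKS3}. Very recently Freitas and Kraus \cite{FK}
treated almost all real quadratic fields. There are also results for exponents in
congruence classes, over $\Q(\sqrt5)$ and $\Q(\sqrt{17})$ in \cite{CES}, and over
a class of fields that includes the layers of the $\Z_3$-extension of $\Q$ in \cite{DG}.

Each of these results either concerns quadratic fields or restricts the small
primes, the class group or the $S$-units of $K$. In this paper we show that
$\cP(K)$ is large without any restriction of that kind, in every degree. We do
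not prove asymptotic FLT: when (a) and (b) hold, the conclusion of \cite{FKS} is
stronger than ours. On the other hand, our theorems apply to fields over which the
$S$-unit criteria are false (Section~\ref{sec:examples}).

We measure a set of primes $\cA$ by its upper and lower logarithmic densities
$\ud(\cA)$ and $\ld(\cA)$. These are the upper and lower limits of
\[
\frac{1}{\log\log X}\sum_{p\in\cA,\ p\le X}\frac1p\qquad (X\to\infty).
\]
Call $K$ \emph{admissible} if it is totally real, or if Serre's conjecture holds over
$K$ in the form of Conjecture~\ref{conj:Serre} below. Thus no conjecture is involved
for totally real fields. The Eichler--Shimura conjecture is never used.

\subsection*{Finitely many exceptions in each degree}
Let $r_K$ be the number of fields in the decomposition of $K\otimes_\Q K$ as a
product of fields. Then $r_K\le[K:\Q]$, and $r_K=2$ when the Galois group acts
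doubly transitively on the embeddings of $K$.

\begin{thm}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Call an
admissible field $K$ \emph{exceptional} if $\ud(\cP(K))<c/r_K$. If
$K_1,\dots,K_m$ are exceptional and pairwise linearly disjoint over $\Q$, then
\[
\sum_{i=1}^m\frac1{r_{K_i}}\le C .
\]
\end{thm}

The proof is in Section~\ref{sec:main}. We write $\widetilde K$ for the Galois closure of $K$,
and call $K$ \emph{primitive} if its only subfields are $\Q$ and $K$.

\begin{cor}\label{cor:finite}
For every $n\ge2$ there is a finite set $\cF_n$ of number fields, all different
from $\Q$, such that
\[
\ud(\cP(K))\ge c/n
\]
for every admissible $K$ of degree at most $n$ that contains no member of $\cF_n$.
In particular this holds for all but finitely many primitive totally real fields
of degree~$n$.
\end{cor}
\begin{proof}
A pairwise linearly disjoint family of exceptional fields of degree at most $n$
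has at most $Cn$ members. Choose a maximal one, $K_1,\dots,K_m$. Any exceptional
$K$ of degree at most $n$ fails to be linearly disjoint from some $K_i$, and hence
$K\cap\widetilde K_i\ne\Q$. Let $\cF_n$ consist of the subfields of the
$\widetilde K_i$ other than $\Q$.
\end{proof}

Doubly transitive fields are primitive, so the same argument gives a statement
about all degrees at once.

\begin{cor}
All but finitely many totally real fields with doubly transitive Galois group
satisfy $\ud(\cP(K))\ge c/2$.
\end{cor}

\subsection*{Explicit densities}
Let $G=\Gal(\widetilde K(\zeta_3)/\Q)$, with commutator subgroup $G'$. An element
of $G$ is a \emph{derangement} if it fixes no embedding of $K$ into $\overline\Q$.
Among the cosets of $G'$ whose elements move $\zeta_3$, choose one in which the
proportion of derangements is least, and call this proportion $\delta(K)$.
Note that $\delta(K)<1$ exactly when $\zeta_3\notin K$.

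Theorem~\ref{thm:main} rests only on published results. The next two theorems also
use a theorem from the unrefereed preprint of Hughes \cite{Hughes}, which we state as
Theorem~\ref{thm:Hughes}.

\begin{thm}\label{thm:every}
Every admissible field $K$ satisfies
\[
\ld(\cP(K))\ge1-\frac{\delta(K)}{\log(3/2)} .
\]
\end{thm}

\begin{thm}\label{thm:most}
Given $n\ge 2$ and $\varepsilon>0$, there is a finite set $\cL$ of non-abelian Galois
extensions of $\Q$ such that
\[
\ud(\cP(K))\ge1-\delta(K)-\varepsilon
\]
for every admissible $K$ of degree at most $n$ for which $\widetilde K(\zeta_3)$
contains no member of~$\cL$.
\end{thm}

\begin{cor}\label{cor:Sn}
Let $K$ be totally real of degree $n\ge5$.
\begin{enumerate}
\item[(i)] If $\Gal(\widetilde K/\Q)=S_n$ then $\ld(\cP(K))>0.09$.
\item[(ii)] For fixed $n$, all but finitely many $K$ as in \textup{(i)} satisfy
$\ud(\cP(K))>0.63$.
\item[(iii)] If $\Gal(\widetilde K/\Q)$ is $A_n$ or $S_n$, then
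$\ld(\cP(KA))>0.01$ for every real abelian number field $A$. In particular this
holds for every layer $K\cdot\Q(\zeta_{2^r})^+$.
\end{enumerate}
\end{cor}
\begin{proof}
The number $D_n$ of derangements in $S_n$ satisfies $|D_n-n!/e|<1$. The even
ones outnumber the odd ones by $(-1)^{n-1}(n-1)$, which is the determinant of the
matrix with zeros on the diagonal and ones elsewhere. The proportions of
derangements in the two cosets of $A_n$ are therefore $(D_n\pm(n-1))/n!$.
In (i) we have $G=S_n\times\Z/2\Z$, so $\delta(K)<1/e$, and
$1-1/(e\log(3/2))=0.092\ldots$

A normal subgroup of $S_n\times\Z/2\Z$ with non-abelian quotient lies in the
second factor. So every non-abelian Galois subfield of $\widetilde K(\zeta_3)$
contains $K$, and Theorem~\ref{thm:most} excludes only finitely many $K$.
As $1-1/e>0.632$, we obtain (ii).

For $KA$ the group $G'$ is $A_n$, acting trivially on $A$. The coset of complex
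conjugation shows that $\delta(KA)$ is at most the proportion of derangements in
$A_n$. This is $2/5$ for $n=5$, and is less than $1/e+1/120<2/5$ for $n\ge6$. Finally
$1-0.4/\log(3/2)=0.013\ldots$
\end{proof}

Part (iii) should be compared with \cite[Theorem 3]{FKS}, where the layers
$K\cdot\Q(\zeta_{2^r})^+$ are treated assuming (a), (b) and that the class number
of $K$ is odd.

\subsection*{The method}
We use auxiliary primes $q=kp+1$, as Sophie Germain and Wendt did. Adleman,
Heath-Brown \cite{AHB} and Fouvry \cite{Fouvry} showed that there are enough of
them to prove the first case of Fermat's Last Theorem over $\Q$ for infinitely many
$p$, and our count of the prime factors of Wendt's resultants is taken from
\cite{AHB}. The combination of such primes with the modular method is due to Kraus,
who used it in \cite{Kraus} to treat $\Q(\sqrt5)$ for $5\le p<10^7$.

The difficulty over a general field is that $K$ must have a prime of norm $q$,
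while $q-1$ must have a prime factor larger than $q^{2/3}$. We know of no theorem
that produces such $q$ for an arbitrary non-abelian $K$. We get around this in two
ways. Theorems~\ref{thm:main} and~\ref{thm:most} use orthogonality: a set of
primes of positive density cannot be biased against many independent fields at
once. Theorem~\ref{thm:every} uses the fact that there may be too few derangements
to account for all the auxiliary primes.

\section{The Frey curve}

The following is \cite[Conjecture 4.1]{FKS}. See \cite{SS} for the terminology.

\begin{conj}\label{conj:Serre}
Let $p$ be unramified in $K$. Let $\rb:G_K\to\GL_2(\overline\F_p)$ be continuous,
odd and irreducible, with cyclotomic determinant, and finite flat at the primes above
$p$. Then there is a weight $2$ mod $p$ eigenform over $K$, of level the Serre
conductor of $\rb$, whose $T_\fq$-eigenvalue is $\Tr\rb(\Frob_\fq)$ for all $\fq$
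prime to $p$ and to the level.
\end{conj}

In this section and the next, $K$ is a fixed admissible field and $\cE$ is the set
of primes not in $\cP(K)$. Choose an odd prime ideal in each ideal class. Let $S$
consist of these primes and the primes above $2$. For each $p\in\cE$ fix a solution
of \eqref{eqn:Fermat}, scaled so that $a\OO_K+b\OO_K+c\OO_K$ is one of the chosen
ideals. We consider only $p\ge5$ that are unramified in $K$ and lie below no
prime of $S$. Let $\rb_p$ be the representation of $G_K$ on the $p$-torsion of
\[
E_p:\ Y^2=X(X-a^p)(X+b^p).
\]
This model has $c_4=16(c^{2p}-a^pb^p)$ and $\Delta=16(abc)^{2p}$. A prime
$\fq\notin S$ divides at most one of $a,b,c$. So $E_p$ has good reduction at $\fq$ if
$\fq\nmid abc$. Otherwise the model is minimal at $\fq$, the reduction is
multiplicative, and $p\mid\ord_\fq(\Delta)$. It follows that $\rb_p$ is finite flat above
$p$, and is unramified at every $\fq\notin S$ with $\fq\nmid p$. For such $\fq$,
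\begin{equation}\label{eqn:trace}
\Tr\rb_p(\Frob_\fq)\equiv
\begin{cases}
a_\fq(E_p)&\text{if }\fq\nmid abc,\\
\pm(\Nm\fq+1)&\text{if }\fq\mid abc
\end{cases}
\pmod p .
\end{equation}
Conductor exponents of elliptic curves over $K$ are bounded. We may therefore fix
an ideal $\cN$ with support $S$ that is divisible by the $S$-part of the conductor
of every $E_p$.

The next lemma is a form of the usual modular argument. For totally real fields
compare \cite[Section 2.1]{FK}.

\begin{lem}\label{lem:systems}
After removing finitely many primes, $\cE$ is a union of finitely many (possibly
zero) infinite sets $\cE_i$ with the following property. For each $i$ there are
integers $t_i(\fq)$, indexed by $\fq\notin S$, such that
$|t_i(\fq)|\le2\sqrt{\Nm\fq}$ and
\[
\Tr\rb_p(\Frob_\fq)\equiv t_i(\fq)\pmod p
\qquad(p\in\cE_i,\ \fq\notin S,\ \fq\nmid p).
\]
\end{lem}
\begin{proof}
We first find a finite list of systems of algebraic integers $(t(\fq))_{\fq\notin S}$
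such that, for every large $p\in\cE$, the traces of $\rb_p$ agree with one of them
modulo a prime of $\overline\Q$ above $p$.

\smallskip\noindent\textbf{Case (I): $\rb_p$ is absolutely irreducible.}
Suppose $K$ is totally real. For large $p$ the curve $E_p$ is modular
\cite[Corollary 2.1]{FS}. By level lowering \cite[Theorem 7]{FS}, $\rb_p$ arises from
a Hilbert newform of parallel weight $2$ and level dividing $\cN$.

If $K$ is not totally real, Conjecture~\ref{conj:Serre} gives a mod $p$ eigenform
of level dividing $\cN$. For large $p$ it lifts to a complex eigenform
\cite[Proposition 2.1]{SS}. By \cite{Harder}, the eigenvalues of a non-cuspidal
complex eigenform are given by a sum of two algebraic Hecke characters, and this
would make $\rb_p$ absolutely reducible.

In both situations the traces come from one of finitely many cuspidal eigenforms
of weight $2$. By \cite[Corollary 2.5]{JS} their eigenvalues satisfy
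\begin{equation}\label{eqn:JS}
|t(\fq)|<\Nm\fq+1.
\end{equation}

\noindent\textbf{Case (II): $\rb_p$ is absolutely reducible.}
(For totally real $K$ this happens for only finitely many $p$, by
\cite[Theorem 6]{FS}.) Let $\phi:G_K\to\overline\F_p^\times$ be one of the two
constituents. Its conductor away from $p$ divides $\cN$. At $\fp\mid p$ the curve
$E_p$ is semistable and $\fp$ is unramified. By \cite[\S\S1.11--1.12]{Serre}, the
restriction of $\phi$ to inertia is trivial, cyclotomic, or fundamental of level
$2$. In the last case $\fp$ has even residue degree, since $\phi$ is defined on
the whole decomposition group. Fix a prime of $\overline\Q$ above $p$. Class field
theory now gives a set $T$ of embeddings $K\to\overline\Q$ such that
\[
\phi(\alpha\OO_K)\equiv\prod_{\sigma\in T}\sigma(\alpha)
\]
for all $\alpha\equiv1\pmod{\cN}$ that are prime to $p$ and positive at the real
places.

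If the product differs from $1$ at some unit $\alpha$ of this kind, then
$T$ occurs for only finitely many $p$. Otherwise the product defines a character on
the principal ray modulo $\cN$. That character has finitely many extensions to
$\overline\Q^\times$-valued characters of the group of ideals prime to $\cN$. One of
them reduces to $\phi$, because $\overline\F_p^\times$-valued characters of the
narrow ray class group lift to characteristic zero. So for large $p$ the traces
come from one of finitely many sums of two such characters.

\smallskip
Assign to each large $p\in\cE$ a system obtained in this way, keeping the two
cases separate. Discard the systems assigned to only finitely many $p$. Let $t$
be a remaining system and fix $\fq\notin S$. By \eqref{eqn:trace} and Hasse's bound,
$t(\fq)$ is congruent, modulo primes above infinitely many $p$, to an element of the
finite set
\[
\{m\in\Z:|m|\le2\sqrt{\Nm\fq}\}\cup\{\pm(\Nm\fq+1)\}.
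\]
Hence it lies in this set. It remains to exclude $t(\fq)=\pm(\Nm\fq+1)$. In
Case (I) this is \eqref{eqn:JS}.

In Case (II), the equality would force $E_p$ to have multiplicative reduction at
$\fq$ for all large $p$ assigned to $t$. An elliptic curve that is multiplicative
at a fixed prime and semistable above $p$ has irreducible $p$-torsion once $p$
is large in terms of the field and that prime
(\cite[Proposition 6.1]{SS}, applied over $\widetilde K$). For $p>\Nm\fq$ the element
$\rb_p(\Frob_\fq)$ has two distinct eigenvalues in $\F_p$, so any invariant line over
$\overline\F_p$ would be defined over $\F_p$. Thus $\rb_p$ is absolutely irreducible,
a contradiction.
\end{proof}

We do not know that $t_i$ comes from an elliptic curve, or even from an
$\ell$-adic representation when $K$ is arbitrary. The representations $\rb_p$
are a sufficient substitute.

\begin{lem}\label{lem:two}
For each $i$, the primes $\fq$ with $t_i(\fq)=\pm2$ have natural density zero.
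\end{lem}
\begin{proof}
For $p\in\cE_i$ let $\Gamma\subseteq\GL_2(\F_p)$ be the image of $\rb_p$. By
Chebotarev's theorem, the upper density in question is at most the proportion of
elements of $\Gamma$ with trace $\pm2$. As $\cE_i$ is infinite, it suffices to show
that this proportion tends to $0$ as $p\to\infty$.

Partition $\Gamma$ according to the cyclic subgroup that an element generates.
Let $g\in\Gamma$ have eigenvalues $\alpha,\beta$. Let
$H\subset(\overline\F_p^\times)^2$ be generated by $(\alpha,\beta)$, and put $m=\#H$.
As $g^k$ runs through the generators of $\langle g\rangle$, the pair
$(\alpha^k,\beta^k)$ runs equally often through the $\varphi(m)$ generators of $H$.

Suppose $H$ has $s$ points on the line $u+v=2$. For $(\xi,\eta)\ne(1,1)$ the equations
$u+v=2=\xi u+\eta v$ have at most one solution. So the quotients of ordered pairs of
distinct points among these $s$ are all different. Hence $s(s-1)<m$ and
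$s\le2\sqrt m$. The same holds for the line $u+v=-2$. Therefore the proportion of
generators of $\langle g\rangle$ with trace $\pm2$ is at most $4\sqrt m/\varphi(m)$.

Given $\varepsilon>0$, choose $m_0$ so that this is less than $\varepsilon$ for
$m>m_0$. If $m\le m_0$ then $\det g$ has order at most $m_0$. The map
$\det:\Gamma\to\F_p^\times$ is onto, as $p$ is unramified in $K$, so such $g$ form a
proportion at most $m_0^2/(p-1)$ of $\Gamma$. The total proportion is at most
$\varepsilon+m_0^2/(p-1)$, which proves the lemma.
\end{proof}

\section{Auxiliary primes}

\begin{prop}\label{prop:aux}
Fix $\theta>2/3$. There are $o(x/\log x)$ primes $q\le x$ such that
\begin{enumerate}
\item[(i)] $q\equiv2\pmod3$;
\item[(ii)] $K$ has a prime of norm $q$;
\item[(iii)] $q-1$ has a prime factor $p\in\cE$ with $p>x^\theta$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $q=kp+1$, and let $\fq$ have norm $q$. Then $k<x^{1-\theta}$, and $3\nmid k$ by (i).
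For large $x$ the prime $p$ lies in some $\cE_i$, and $\fq\notin S$. Let $(a,b,c)$ be
the solution chosen for $p$.

Suppose first that $\fq\nmid abc$. Then $(a/c)^p$ and $(b/c)^p$ reduce to $k$-th
roots of unity in $\F_q$ with sum $-1$. So $q$ divides the integer
\[
W_k=\prod_{\xi^k=\eta^k=1}(1+\xi+\eta).
\]
A factor can vanish only if $\xi$ is a primitive cube root of unity, so
$0<|W_k|\le3^{k^2}$. Thus $W_k$ has at most $2k^2$ prime factors. Summing over $k$
gives $O(x^{3-3\theta})=o(x/\log x)$ possibilities for $q$.

Suppose next that $\fq\mid abc$. By \eqref{eqn:trace},
\[
t_i(\fq)\equiv\pm(q+1)\equiv\pm2\pmod p.
\]
But $|t_i(\fq)|+2\le2\sqrt x+2<p$ for large $x$, so $t_i(\fq)=\pm2$. By
Lemma~\ref{lem:two} this leaves $o(x/\log x)$ possibilities for $q$.
\end{proof}

We now fix notation for the next two sections. For a function $h$ on the primes and
a set of primes $\cA$, put
\[
\av{h}=\frac1x\sum_{q\le x}h(q)\log q,\qquad
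s_x(\cA)=\sum_{p\in\cA,\ x^{2/3}<p\le x}\frac1p .
\]
Let $x_j=\exp((3/2)^j)$, so that $x_j^{2/3}=x_{j-1}$. By Mertens' theorem $s_x(\cA)$ is
bounded. Hence $\ud(\cA)$ and $\ld(\cA)$ are the upper and lower limits of
\begin{equation}\label{eqn:density}
\frac1{\log(3/2)}\cdot\frac1J\sum_{j=1}^Js_{x_j}(\cA)\qquad(J\to\infty).
\end{equation}
Given $2/3<\theta<\theta'<1$, let $I_x^{\cA}$ be the indicator function of the primes
$q\le x$ for which $q-1$ has a prime factor $p\in\cA$ with $x^\theta<p\le x^{\theta'}$.
We omit $\cA$ when it is the set of all primes. Since $q-1$ has at most one prime
factor exceeding $x^\theta$, we have $I_x=I_x^{\cP(K)}+I_x^{\cE}$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We need Fouvry's theorem \cite{Fouvry}, in the form used in \cite{AHB}.

\begin{thm}[Fouvry]\label{thm:Fouvry}
There are constants $\theta>2/3$ and $c_1>0$ such that, for all large $x$, at least
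$c_1x/\log x$ primes $q\le x$ with $q\equiv2\pmod3$ have the property that $q-1$ has a prime
factor exceeding $x^\theta$.
\end{thm}

Fix this $\theta$. By the upper bound sieve \cite[Theorem 3.12]{HR}, the number of
primes $q\le x$ for which $q-1$ has a prime factor exceeding $x^{\theta'}$ is
\[
\ll\sum_{k\le x^{1-\theta'}}\frac{x}{\varphi(k)\log^2(x/k)}
\ll(1-\theta')\frac{x}{\log x}+\frac{x}{\log^2x},
\]
with absolute implied constants. Let $R_x$ be the product of $I_x$ and the indicator
function of $q\equiv2\pmod 3$. We may then fix absolute constants $\theta'<1$ and
$c_0>0$ such that
\begin{equation}\label{eqn:lower}
\av{R_x}\ge c_0\qquad\text{for all large }x.
\end{equation}
The Brun--Titchmarsh inequality $\pi(x;p,1)\le2x/((p-1)\log(x/p))$ gives
\begin{equation}\label{eqn:BT}
\av{I_x^{\cA}}\le C_1s_x(\cA),\qquad C_1=\frac4{1-\theta'} .
\end{equation}
We prove the theorem with $c=c_0^2/(4C_1)$ and $C=4/c_0^2$.

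Let $K_1,\dots,K_m$ be as in the statement. Write $r_i=r_{K_i}$ and
$\cP_i=\cP(K_i)$, and let $\nu_i(q)$ be the number of primes of $K_i$ of norm $q$.
For unramified $q$ this is the number of embeddings of $K_i$ fixed by $\Frob_q$.
The average number of fixed points of a finite group is its number of orbits. So
Chebotarev's theorem and linear disjointness give
\begin{equation}\label{eqn:orth}
\av{\nu_i}\to1,\qquad\av{\nu_i^2}\to r_i,\qquad\av{\nu_i\nu_j}\to1\quad(i\ne j).
\end{equation}
Applying Proposition~\ref{prop:aux} to $K_i$, and then Cauchy--Schwarz and
\eqref{eqn:BT}, we find
\begin{equation}\label{eqn:small}
\av{\nu_iR_x}\le\av{\nu_iI_x^{\cP_i}}+o(1)
\le\bigl(C_1r_i\,s_x(\cP_i)\bigr)^{1/2}+o(1).
\end{equation}

Now put
\[
W=\sum_{i=1}^m\frac1{r_i},\qquad Z=\sum_{i=1}^m\frac{1-\nu_i}{r_i}.
\]
By \eqref{eqn:orth} we have $\av{Z^2}\to\sum_i(r_i-1)/r_i^2\le W$. So
$\av{ZR_x}\le\sqrt W+o(1)$ by Cauchy--Schwarz. Together with \eqref{eqn:lower} and
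\eqref{eqn:small}, this yields
\[
c_0W\le\sqrt W+\sum_{i=1}^m\frac1{r_i}\bigl(C_1r_i\,s_x(\cP_i)\bigr)^{1/2}+o(1).
\]
Average this over $x=x_1,\dots,x_J$. As $K_i$ is exceptional and $\log(3/2)<1$,
formula \eqref{eqn:density} shows that the average of $s_x(\cP_i)$ is at most $c/r_i$
for large $J$. Using the concavity of the square root and letting $J\to\infty$, we obtain
\[
c_0W\le\sqrt W+(C_1c)^{1/2}\,W=\sqrt W+\tfrac12c_0W .
\]
Hence $W\le4/c_0^2$. \qed

\section{Proofs of Theorems~\ref{thm:every} and~\ref{thm:most}}

For $w\ge2$ let $\Lambda_w(m)=\prod_{\ell\le w}\ell/(\ell-1)$, the product being over
primes, if $m$ has no prime factor up to $w$. Let $\Lambda_w(m)=0$ otherwise.
The following is a special case of \cite[Theorem 3]{Hughes}. Its proof adapts a
method of L\"u, Wang and Wu, which goes back to the work \cite{PD} on the
Poisson--Dirichlet law for shifted primes.

\begin{thm}[Hughes]\label{thm:Hughes}
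There is an absolute constant $B>0$ such that, with $w=(\log x)^B$,
\[
\sum_{q\le x}f(q-1)\log q=\sum_{2\le m\le x}\Lambda_w(m)f(m-1)+O\bigl(x(\log x)^{-1/4}\bigr)
\]
uniformly over all multiplicative functions $f$ with $|f|\le1$.
\end{thm}

Fix $2/3<\theta<\theta'<1$. Let $\sigma_x(\cA)$ be the sum of $1/p$ over the
$p\in\cA$ with $x^\theta<p\le x^{\theta'}$.

\begin{lem}\label{lem:AP}
Fix coprime integers $u$ and $M\ge1$, and let $\one_u$ be the indicator function of the
class $u$ modulo $M$. For every set of primes $\cA$,
\[
\av{\one_uI_x^{\cA}}=\frac{\sigma_x(\cA)}{\varphi(M)}+o(1).
\]
\end{lem}
\begin{proof}
We first note that a periodic function on the positive integers is a finite linear
combination of multiplicative functions bounded by $1$. By the Chinese remainder
theorem it is enough to check this for a prime power period $\ell^k$. Write
$m=\ell^vm'$ with $\ell\nmid m'$. Let $\chi$ be a Dirichlet character modulo $\ell^k$,
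and let $V$ be a set of non-negative integers containing $0$. Then
$m\mapsto\one_V(v)\chi(m')$ is multiplicative. These functions span a space containing
every function of $\min(v,k)$ and $m'\bmod\ell^k$, as required.

So Theorem~\ref{thm:Hughes} remains true when $f$ is multiplied by a fixed
periodic function. We take the indicator function of the class $u-1$ modulo $M$.
Apply the result once with $f=1$, and once with $f$ the indicator function of the
integers having no prime factor in $\cA\cap(x^\theta,x^{\theta'}]$. Subtracting gives
\[
x\av{\one_uI_x^{\cA}}=\sum_{\substack{p\in\cA\\x^\theta<p\le x^{\theta'}}}\;
\sum_{\substack{2\le m\le x\\ m\equiv u\ (M),\ m\equiv1\ (p)}}\Lambda_w(m)+o(x).
\]
The inner sum runs over a progression with $\gg x^{1-\theta'}$ terms, and
$w=x^{o(1)}$. By the fundamental lemma of the sieve \cite[Theorem 2.5]{HR} it equals
\[
(1+o(1))\frac{x}{Mp}\prod_{\ell\le w,\ \ell\nmid M}\Bigl(1-\frac1\ell\Bigr)
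\prod_{\ell\le w}\frac{\ell}{\ell-1}=(1+o(1))\frac{x}{\varphi(M)p},
\]
uniformly in $p$. As $\sigma_x(\cA)$ is bounded, the lemma follows.
\end{proof}

Let $K$ be admissible and put $\delta=\delta(K)$. Let $U\subset G$ be a coset of $G'$
that attains $\delta$, and put $\gamma=\#U/\#G$. Write $U=D\sqcup F$, where $D$ is the
set of derangements in $U$. These three sets are stable under conjugation. We
regard class functions on $G$ as functions on the unramified primes by means of
Frobenius.

By the Kronecker--Weber theorem, the condition $\Frob_q\in U$ is a congruence
condition on $q$, of density $\gamma$. So Lemma~\ref{lem:AP} gives
\begin{equation}\label{eqn:coset}
\av{\one_UI_x^{\cA}}=\gamma\,\sigma_x(\cA)+o(1).
\end{equation}
If $\Frob_q\in F$, then $q\equiv2\pmod3$ and $K$ has a prime of norm $q$. So
Proposition~\ref{prop:aux} gives
\begin{equation}\label{eqn:F}
\av{\one_FI_x^{\cE}}=o(1).
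\end{equation}

\subsection*{Proof of Theorem~\ref{thm:every}}
By \eqref{eqn:coset}, \eqref{eqn:F} and Chebotarev's theorem,
\[
\gamma\,\sigma_x(\cE)=\av{\one_DI_x^{\cE}}+o(1)\le\av{\one_D}+o(1)=\gamma\delta+o(1).
\]
By Mertens' theorem,
\[
s_x(\cE)\le\sigma_x(\cE)+\log(3/2)-\log(\theta'/\theta)+o(1).
\]
Letting $\theta\to2/3$ and $\theta'\to1$, we obtain $\limsup_xs_x(\cE)\le\delta$.
By \eqref{eqn:density} this gives $\ud(\cE)\le\delta/\log(3/2)$, which is the
assertion. \qed

\subsection*{Proof of Theorem~\ref{thm:most}}
Choose $\theta,\theta'$ with $\log(\theta'/\theta)\ge(1-\varepsilon/2)\log(3/2)$. For
each irreducible Artin character $\chi$ of $G_\Q$ of degree at least $2$, put
$\Delta_\chi(x)=\av{\chi I_x}$. By Chebotarev's theorem, finitely many distinct
$\chi$ are asymptotically orthonormal for $\av{\cdot}$. So Bessel's inequality gives
$\sum_\chi|\Delta_\chi(x)|^2\le1+o(1)$ over any fixed finite set of $\chi$.

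There are countably many $\chi$, and each $\Delta_\chi$ is bounded. By a diagonal argument
there is a sequence of integers $J\to\infty$ along which all the limits
\[
m_\chi=\lim\frac1J\sum_{j=1}^J|\Delta_\chi(x_j)|^2
\]
exist. Then $\sum_\chi m_\chi\le1$. Put $N=2\cdot n!$ and
$\eta=\varepsilon\log(3/2)/(2N^2)$. Let $\cL$ be the set of fields cut out by the
finitely many $\chi$ with $m_\chi>\eta^2$. These fields are non-abelian.

Now let $K$ be as in the theorem. Then $\#G\le N$, and $m_\chi\le\eta^2$ for every
irreducible character $\chi$ of $G$ of degree at least $2$. Expand $\one_F$ in
irreducible characters. The characters of degree one contribute the average of
$\one_F$ over cosets of $G'$, so
\[
\one_F=(1-\delta)\one_U+\sum_{\chi(1)\ge2}b_\chi\chi,\qquad|b_\chi|\le1 .
\]
Using \eqref{eqn:coset} and \eqref{eqn:F}, we deduce that
\begin{align*}
\gamma\,s_x(\cP(K))&\ge\av{\one_FI_x^{\cP(K)}}+o(1)=\av{\one_FI_x}+o(1)\\
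&\ge(1-\delta)\,\gamma\log(\theta'/\theta)-\sum_{\chi(1)\ge2}|\Delta_\chi(x)|+o(1).
\end{align*}
Average over $x_1,\dots,x_J$ and let $J\to\infty$ along the chosen sequence. The sum has
at most $N$ terms, and $\gamma\ge1/N$. By Cauchy--Schwarz and \eqref{eqn:density},
\[
\log(3/2)\,\ud(\cP(K))\ge(1-\delta)\log(\theta'/\theta)-N^2\eta
\ge(1-\delta-\varepsilon)\log(3/2).
\]
This proves the theorem. \qed

\section{Examples and Comparisons}\label{sec:examples}

In \cite{FKS}, hypothesis (b) serves to show that there is no elliptic curve over $K$
with full $2$-torsion and conductor $\mP$. Such a curve defeats the criteria of
\cite{FS} and \cite{FKS}. We check that our results reach fields where one exists.

\begin{prop}
For every $n\ge5$ there are infinitely many totally real fields $K$ of degree $n$,
with Galois group $A_n$ or $S_n$, such that $2\OO_K=\mP^n$ and some elliptic curve over
$K$ has full $2$-torsion and conductor $\mP$.
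\end{prop}
\begin{proof}
Fix $m>4n$ coprime to $n$. For $g\in\Z[X]$ of degree at most $n-3$, let
\[
f_g=X^n+2^m(X-1)\bigl(1+Xg(X)\bigr).
\]
All roots of $f_g$ have $2$-adic valuation $m/n$. So a root $\lambda$ generates a field
$K$ of degree $n$ with $2\OO_K=\mP^n$, and $\ord_\mP(\lambda)=m>4\ord_\mP(2)$. Since
$f_g(0)=-2^m$ and $f_g(1)=1$, the element $\lambda$ is a $\{\mP\}$-unit and $1-\lambda$
is a unit. By \cite[Proposition 4.3]{FKS}, the existence of such a $\lambda$ is
equivalent to that of the required curve.

Suppose for a moment that the $n-2$ coefficients of $g$ are indeterminates. Lagrange
interpolation expresses them in terms of any ordered $(n-2)$-tuple of distinct roots
of $f_g$, always by the same rational functions. So every such tuple is algebraically
independent, and any two are conjugate. The Galois group therefore has order at least
$n!/2$, and contains $A_n$. By Hilbert's irreducibility theorem the same holds for a set
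of integral $g$ of density one.

Next choose $g_0$ of degree $n-3$ such that $X(X-1)g_0$ has $n-1$ distinct real roots.
If $g/T$ is close to $g_0$ for a large real number $T$, then $f_g$ has $n-1$ real roots
near those, and so all its roots are real. This holds for a positive proportion of the
integral $g$. We thus obtain infinitely many suitable polynomials. They define
infinitely many fields, because the $\{\mP\}$-unit equation has only finitely many
solutions in each field.
\end{proof}

These fields satisfy (a), and necessarily fail (b). Corollary~\ref{cor:finite} applies to
all but finitely many of them in each degree, and Corollary~\ref{cor:Sn}(iii) applies
to all of them.

\subsection*{What is not proved}
We expect that there are no exceptional fields apart from those containing
$\zeta_3$. We have not proved this, and the proof of Corollary~\ref{cor:finite} does not
identify $\cF_n$. By Proposition~\ref{prop:aux}, the set $\cP(K)$ would be infinite for
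a given admissible $K$ if Theorem~\ref{thm:Fouvry} were known for those $q$ that are
norms of primes of $K$. Asymptotic FLT itself appears to be beyond this method,
which controls the auxiliary primes only on average over $p$.

\begin{thebibliography}{99}

\bibitem{AHB} L.\ M.\ Adleman and D.\ R.\ Heath-Brown,
\emph{The first case of Fermat's last theorem},
Invent.\ Math.\ \textbf{79} (1985), 409--416.

\bibitem{CES} I.\ Chen, A.\ Efemwonkieke and D.\ Sun,
\emph{Fermat's Last Theorem over $\Q(\sqrt5)$ and $\Q(\sqrt{17})$},
arXiv:2203.07870.

\bibitem{DG} L.\ Dieulefait and F.\ Golfieri Madriaga,
\emph{On Fermat's Last Theorem over the $\Z_3$-extension of $\Q$ and other fields},
arXiv:2507.16883.

\bibitem{Fouvry} \'E.\ Fouvry,
\emph{Th\'eor\`eme de Brun--Titchmarsh; application au th\'eor\`eme de Fermat},
Invent.\ Math.\ \textbf{79} (1985), 383--407.

\bibitem{FK} N.\ Freitas and A.\ Kraus,
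\emph{Asymptotic Fermat over almost all real quadratic fields},
arXiv:2612.28053.

\bibitem{FKS} N.\ Freitas, A.\ Kraus and S.\ Siksek,
\emph{Class field theory, Diophantine analysis and the asymptotic Fermat's Last Theorem},
Adv.\ Math.\ \textbf{363} (2020). We follow the numbering of arXiv:1902.07798.

\bibitem{FKS2} N.\ Freitas, A.\ Kraus and S.\ Siksek,
\emph{On asymptotic Fermat over $\Z_p$ extensions of $\Q$},
arXiv:2003.04029.

\bibitem{FKS3} N.\ Freitas, A.\ Kraus and S.\ Siksek,
\emph{Local criteria for the unit equation and the asymptotic Fermat's Last Theorem},
arXiv:2012.12666.

\bibitem{FS} N.\ Freitas and S.\ Siksek,
\emph{The asymptotic Fermat's Last Theorem for five-sixths of real quadratic fields},
Compos.\ Math.\ \textbf{151} (2015), 1395--1415.

\bibitem{HR} H.\ Halberstam and H.-E.\ Richert,
\emph{Sieve Methods}, Academic Press, 1974.

\bibitem{Harder} G.\ Harder,
\emph{Eisenstein cohomology of arithmetic groups. The case $\GL_2$},
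Invent.\ Math.\ \textbf{89} (1987), 37--118.

\bibitem{Hughes} S.\ D.\ Hughes,
\emph{Two-point Chowla and multiplicative functions at shifted primes},
preprint, arXiv:2612.15815.

\bibitem{JS} H.\ Jacquet and J.\ A.\ Shalika,
\emph{On Euler products and the classification of automorphic representations I},
Amer.\ J.\ Math.\ \textbf{103} (1981), 499--558.

\bibitem{Kraus} A.\ Kraus,
\emph{Sur le th\'eor\`eme de Fermat sur $\Q(\sqrt5)$},
arXiv:1410.2420.

\bibitem{PD} OpenAI,
\emph{The Poisson--Dirichlet law for prime predecessors},
preprint, 2026, \url{github.com/openai/math}.

\bibitem{SS} M.\ H.\ \c{S}eng\"un and S.\ Siksek,
\emph{On the asymptotic Fermat's Last Theorem over number fields},
Comment.\ Math.\ Helv.\ \textbf{93} (2018), 359--375.

\bibitem{Serre} J.-P.\ Serre,
\emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques},
Invent.\ Math.\ \textbf{15} (1972), 259--331.

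\end{thebibliography}
\end{document}
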